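\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MRes}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{IP}{Inverse Problem}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\bd}{\partial\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\title[A converse to the doubling theorem]{A converse to the doubling theorem for\\ nondivergence elliptic measure}
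\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which measures on the boundary of a Lipschitz domain are elliptic measures of uniformly elliptic operators in nondivergence form. In a convex domain they are exactly the doubling probability measures. In any Lipschitz domain, every doubling measure is comparable to one of them. The coefficients come from an average of rank one matrices, modeled on the Kovalev--Onninen version of the Beurling--Ahlfors extension.
\end{abstract}

\maketitle

\section{Introduction}

\begin{IP}
Given a domain $\Omega\subset\R^n$ and a point $p\in\Omega$, describe the measures on $\bd$ that occur as the elliptic measure, with pole $p$, of a uniformly elliptic operator $L=\sum a_{ij}\partial_i\partial_j$.
\end{IP}

Unless stated otherwise, $n\ge2$ and $\Omega$ is a bounded Lipschitz domain. We write $L\in\LL$ if the matrix $A=(a_{ij})$ is symmetric, continuous in $\Omega$, and satisfies $\Lambda^{-1}I\le A\le\Lambda I$ for some $\Lambda$. No continuity at the boundary is assumed. For each $g\in C(\bd)$ there is a unique $u_g\in W^{2,n}_{\loc}(\Omega)\cap C(\overline\Omega)$ with $Lu_g=0$ and boundary values $g$ \cite[Theorem 9.30]{GT}. The elliptic measure $\omega^x=\omega^x_L$ is defined by $u_g(x)=\int g\,d\omega^x$.

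\begin{definition}
Let $\Delta(z,r)=B(z,r)\cap\bd$. A finite Borel measure $\mu$ on $\bd$ is \emph{doubling} if there is a constant $\mathscr D_\mu$ such that
\[
0<\mu(\Delta(z,2r))\le\mathscr D_\mu\,\mu(\Delta(z,r))\qquad\text{for all } z\in\bd,\ r>0.
\]
\end{definition}

For operators in nondivergence form it is known that the elliptic measure
\begin{itemize}
\item can be singular, by Modica, Mortola and Salsa \cite{MMS} in 1982 (see also Wu \cite{Wu});
\item obeys a comparison principle, by Bauman \cite{Ba} in 1984;
\item is always doubling, by Fabes, Garofalo, Mar\'in-Malave and Salsa \cite{FGMS} in 1988.
\end{itemize}
To our knowledge, whether the doubling theorem has a converse has remained open, even for the disc.

For divergence form operators in the half-plane, the converse follows from the method of Caffarelli, Fabes and Kenig \cite{CFK}, who pulled back the Laplacian by the Beurling--Ahlfors extension; see also \cite{FKP}. David and Mayboroda \cite{DM} prescribed the elliptic measure of a planar Cantor set, up to bounded factors, by constructing the Green function before the operator. Changes of variables do not preserve the class $\LL$. Moreover, in divergence form the converse is false for $n\ge3$, since a doubling measure can charge a set of capacity zero. In nondivergence form it turns out to be true in all dimensions.

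\begin{MRes}
If $\Omega$ is convex, a probability measure $\mu$ on $\bd$ equals $\omega^p_L$ for some $L\in\LL$ if and only if $\mu$ is doubling and $p$ is its barycenter. In every bounded Lipschitz domain, each doubling measure on $\bd$ is comparable to $\omega_L^p$ for some $L\in\LL$.
\end{MRes}

The proof rests on an idea of Kovalev and Onninen \cite{KO}. They extend a monotone mapping $f$ to a mapping $F$ of the upper half-space whose differential is a Gaussian average of degenerate matrices. The doubling condition forces the average to be uniformly nondegenerate. We apply this mechanism to the adjoint equation.

Write $M:N=\tr(MN)$ and $\dv^2M=\sum\partial_i\partial_jM_{ij}$. If $G$ is the Green function of $L$ with pole $p$, then the matrix field $M=GA$, extended by zero, satisfies
\begin{equation}\label{adj}
\dv^2M=\omega^p-\delta_p\qquad\text{in }\R^n.
\end{equation}
This equation is linear in $M$, and the matrices with a given bound on the ratio of eigenvalues form a convex cone. So we may look for $M$ as an average. In the half-space $\R^{n-1}\times(0,\infty)$, with $d\mu=w\,dx$ and $\gamma$ the standard Gaussian density, the natural choice is
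\begin{equation}\label{model}
M(x,t)=t\int_{\R^{n-1}}\begin{pmatrix}yy^T&y\\y^T&1\end{pmatrix}w(x-ty)\,\gamma(y)\,dy .
\end{equation}
Integration by parts along the rays $t\mapsto(z+ty,t)$ gives $\dv^2M=\mu$. For $n=2$ and $w=f'$, the matrix \eqref{model} is exactly $t$ times the cofactor matrix of the differential $DF$ from \cite{KO}. In \S\ref{fields} we adapt \eqref{model} to Lipschitz domains.

A nonconvex domain imposes one more condition. Call $h\colon\Omega\to\R$ \emph{locally convex} if it is convex on every ball contained in $\Omega$. At each $z\in\bd$ such a function has a limit $h(z)\in(-\infty,\infty]$ along line segments in $\Omega$, and these boundary values are bounded below (Lemma~\ref{trace}).

\begin{theorem}\label{Thm}
Let $p\in\Omega$ and let $\mu$ be a Borel probability measure on $\bd$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\mu=\omega^p_L$ for some $L\in\LL$;
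\item $\mu=\omega^p_L$ for some $L\in\LL$ with coefficients in $C^\infty(\Omega)$;
\item $\mu$ is doubling, and every locally convex function $h$ on $\Omega$ that is not affine satisfies
\begin{equation}\label{jensen}
h(p)<\int_{\bd}h\,d\mu .
\end{equation}
\end{enumerate}
\end{theorem}

Condition \eqref{jensen} disappears if bounded densities are allowed.

\begin{theorem}\label{Comp}
For every doubling measure $\mu$ on $\bd$ there is $L\in\LL$ with coefficients in $C^\infty(\Omega)$ such that for each $p\in\Omega$
\[
C^{-1}\mu\le\omega_L^p\le C\mu,\qquad C=C(p,\mu,\Omega).
\]
The ellipticity constant of $L$ depends only on $\Omega$ and $\mathscr D_\mu$.
\end{theorem}

Both theorems fail in some bi-Lipschitz images of a disc; see \S\ref{remarks}.

There is also a parabolic version. In that setting singular transition probabilities were found by Fabes and Kenig \cite{FK}, and the doubling theorem is due to Safonov and Yuan \cite{SY}. We state the converse on the torus $\T^n=\R^n/\mathbb Z^n$.

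\begin{proposition}\label{par}
Let $n\ge1$, $p\in\T^n$, and let $\mu$ be a doubling probability measure on $\T^n$. There is a bounded, uniformly elliptic $A\in C^\infty(\T^n\times[0,1))$ such that the diffusion with generator $\sum a_{ij}(x,t)\partial_i\partial_j$, started from $p$ at time $0$, has law $\mu$ at time $1$.
\end{proposition}

Theorem~\ref{Comp} identifies the boundary sets that are negligible for the whole class $\LL$.

\begin{corollary}\label{null}
A Borel set $E\subset\bd$ is null for the elliptic measures of all $L\in\LL$ if and only if it is null for all doubling measures on $\bd$. In the unit ball of $\R^n$, $n\ge3$, there is $L\in\LL$ whose elliptic measure charges a rectifiable curve.
\end{corollary}

\section{Preliminaries}

Let $d(x)=\dist(x,\bd)$. Vectors are columns, matrix fields are symmetric unless stated otherwise, and $d\xi$ is the surface measure on the unit sphere $S^{n-1}$. The letters $c$ and $C$ denote positive constants that may change from line to line.

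We use the following known facts. Part (a) is a consequence of the Krylov--Safonov Harnack inequality \cite[Chapter 9]{GT}. For (b) and (c) see \cite{FGMS}; the constants there do not depend on the smoothness of $A$, so the estimates pass to $\LL$ by approximation.

\begin{proposition}\label{known}
Let $L\in\LL$ and $p\in\Omega$.
\begin{enumerate}[(a)]
\item A nonnegative solution on a ball that vanishes at an interior point vanishes identically. For $x$ in a compact subset of $\Omega$ we have $C^{-1}\omega^p\le\omega^x\le C\omega^p$. Consequently $u_g(x)=\int g\,d\omega^x$ is a solution for each $g\in L^1(\omega^p)$.
\item If $z\in\bd$, $\abs{x-z}\le Kr$ and $d(x)\ge r/K$, then $\omega^x(\Delta(z,r))\ge c$, where $c=c(K,\Lambda,\Omega)$.
\item The measure $\omega^p$ is doubling.
\end{enumerate}
\end{proposition}

The next lemma provides a substitute for the Gaussian in \eqref{model}. Cover $\bd$ by finitely many charts in which $\Omega$ is the region above a Lipschitz graph, and let $e_k$ be the upward unit vector of the $k$th chart. Let $\{\theta_k\}$ be a continuous partition of unity on $\bd$ subordinate to the charts. Let $\psi_k\ge0$ be a smooth probability density on $S^{n-1}$, supported in a small cap around $e_k$. Put
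\[
\Psi(z,\xi)=\sum_k\theta_k(z)\psi_k(\xi),\qquad\text{so that}\qquad\int_{S^{n-1}}\Psi(z,\xi)\,d\xi=1 .
\]

\begin{lemma}\label{cones}
If the caps are small enough, there is $\kappa\in(0,1)$ with the following properties for every sufficiently small $r_0>0$.
\begin{enumerate}[(a)]
\item If $\Psi(z,\xi)>0$ and $0<r\le r_0$, then
\[
B(z+r\xi,\kappa r)\subset\Omega\quad\text{and}\quad B(z-r\xi,\kappa r)\cap\Omega=\varnothing .
\]
\item There are $c>0$ and $0<d_0\le\kappa r_0/6$ such that for each $x\in\Omega$ with $d(x)\le d_0$, and each unit vector $v$, some surface ball $\Delta_{x,v}\subset B(x,3d(x)/\kappa)$ of radius $c\,d(x)$ satisfies
\[
\Psi(z,\xi)\inn{\xi,v}^2\ge c\qquad\text{for } z\in\Delta_{x,v},\quad \xi=\frac{x-z}{\abs{x-z}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the interior and exterior cone property of Lipschitz graphs. For (b), let $z_0\in\bd$ be a nearest point to $x$. Since $\int\psi_k(\xi)\inn{\xi,v}^2d\xi$ is bounded below uniformly in $k$ and $v$, there is $\xi_0$ with $\Psi(z_0,\xi_0)\inn{\xi_0,v}^2\ge c_0$, where $c_0>0$ does not depend on $x$ or $v$. For $r=2d(x)/\kappa$ the point $x-r\xi_0$ lies in $B(z_0-r\xi_0,\kappa r)$, hence outside $\Omega$. Thus $z_1=x-r_1\xi_0\in\bd$ for some $r_1\in[d(x),2d(x)/\kappa]$. By the uniform continuity of $\Psi$ we can take $\Delta_{x,v}=\Delta(z_1,c\,d(x))$ when $c$ and $d_0$ are small.
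\end{proof}

\begin{lemma}\label{trace}
Let $h$ be locally convex in $\Omega$ and $z\in\bd$. The limit $h(z)$ of $h$ along a segment $(z,y]\subset\Omega$ exists in $(-\infty,\infty]$ and does not depend on the segment. It is a Borel function of $z$. There is a constant $C_h$ such that
\begin{equation}\label{up}
-C_h\le h(z+r\xi)\le h(z)+C_hr\qquad\text{if }\Psi(z,\xi)>0,\quad 0\le r\le r_0/2 .
\end{equation}
\end{lemma}

\begin{proof}
The limit exists because $h$ is convex on the segment. Let $\xi$ be the direction of the segment and $e$ the upward vector of a chart at $z$. For small $\epsilon$ the triangle with vertices $z$, $z+\epsilon\xi$, $z+\epsilon e$ lies in $\Omega\cup\{z\}$. Hence
\[
h\big((1-t)(z+s\xi)+t(z+\epsilon e)\big)\le(1-t)h(z+s\xi)+t\,h(z+\epsilon e)
\]
for $0<s<\epsilon$ and $0<t<1$. Letting $s\to0$ and then $t\to0$, we see that the limit along $e$ is at most the limit along $\xi$. Exchanging $e$ and $\xi$ gives equality. Within a chart $h(z)=\lim_jh(z+e/j)$, so this function is Borel.

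The points $z+r_0\xi/2$ and $z+r_0\xi$ in \eqref{up} stay in a compact subset of $\Omega$, where $h$ is bounded. Convexity in $r$ gives first the lower bound and then the upper bound.
\end{proof}

\begin{lemma}\label{max}
Suppose $h$ is locally convex, $L\in\LL$ and $Lu=0$ in $\Omega$. If $h-u$ attains its maximum in $\Omega$, then $h-u$ is constant and $h$ is affine.
\end{lemma}

\begin{proof}
Let the maximum $b$ be attained at $x_0$, and let $\ell$ be an affine function supporting $h$ near $x_0$. Then $\ell\le h\le u+b$ near $x_0$, with equality at $x_0$. By Proposition~\ref{known}(a) the three functions coincide near $x_0$. So the set of maximum points is open and closed, and $h$ is locally affine on it.
\end{proof}

We need two forms of de Rham's theorem on a connected open set $U\subset\R^n$. A function in $C_c^\infty(U)$ with zero integral is the divergence of a vector field in $C_c^\infty(U)$. A vector-valued distribution that annihilates all divergence-free fields in $C_c^\infty(U)$ is a gradient.

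If $f\in C_c^\infty(U)$ is orthogonal to all affine functions, then
\begin{equation}\label{solve}
f=\dv^2Q\quad\text{for some matrix field } Q\in C_c^\infty(U).
\end{equation}
Indeed, $f=\dv V$, and $\int V_j=-\int x_jf=0$. So $V_j=\sum_i\partial_iW_{ij}$, and we let $Q$ be the symmetric part of $W$.

The following alternative is proved by separation, in the spirit of Strassen's theorem on the convex order \cite{St}. Recall that the Hessian of a locally convex function is a positive semidefinite matrix measure, and that this property characterizes locally convex functions among distributions.

\begin{lemma}\label{alt}
Let $U\subset\R^n$ be open and connected. Let $M_0$ be a smooth matrix field on $U$ that is positive definite outside a compact subset of $U$. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item there is $T\in C_c^\infty(U)$ with $\dv^2T=0$ such that $M_0+T$ is positive definite throughout $U$;
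\item there is a locally convex, nonaffine $h$ on $U$ with $\int_UM_0:D^2h\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) fails. Choose a compact $K\subset U$ such that $M_0$ is positive definite outside the interior of $K$. Exhaust $U$ by open sets $U_j\Subset U$ containing $K$, and let $\mathcal T_j$ be the space of $T\in C_c^\infty(U_j)$ with $\dv^2T=0$. In the space of continuous matrix fields on $\overline{U_j}$, the affine subspace $M_0+\mathcal T_j$ misses the open cone of positive definite fields. The Hahn--Banach theorem yields a nonzero positive semidefinite matrix measure $H_j$ on $\overline{U_j}$ that annihilates $\mathcal T_j$ and satisfies
\[
\int M_0:dH_j\le0 .
\]
This inequality forces $\tr H_j(K)>0$, and we normalize so that $\tr H_j(K)=1$. Then $\int_{U\setminus K}M_0:dH_j\le C$. Therefore the measures $H_j$ are locally bounded in $U$, and a subsequence converges weakly to some $H\ge0$ with $\tr H(K)\ge1$.

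If $\zeta\in C_c(U)$, $0\le\zeta\le1$ and $\zeta=1$ on $K$, then $\int\zeta M_0:dH_j\le0$. Passing to the limit and letting $\zeta\uparrow1$, we obtain $\int_UM_0:dH\le0$. Also, $H$ annihilates every $T\in C_c^\infty(U)$ with $\dv^2T=0$.

It remains to show that $H$ is a Hessian. Let $V\in C_c^\infty(U)$ be a divergence-free vector field. For any constant vector $e$, the symmetric part $T$ of $Ve^T$ satisfies $\dv^2T=0$. Hence each column of $H$ is a gradient, say $H_{ij}=\partial_ig_j$. Next, $\int V_j=0$, so $V_j=\sum_i\partial_iW_{ij}$ with $W\in C_c^\infty(U)$. The symmetric part $T$ of $W$ satisfies $\dv^2T=\dv V=0$. It follows that $\inn{g,V}=-\int T:dH=0$. Thus $g=\nabla h$ and $H=D^2h$, which gives (b).
\end{proof}

\section{Matrix fields and doubling measures}\label{fields}

In this section $\mu$ is a doubling probability measure on $\bd$. Define a probability measure on $\bd\times S^{n-1}$ by $d\pi=\Psi(z,\xi)\,d\mu(z)\,d\xi$. Its first marginal is $\mu$. For a smooth function $\rho\ge0$ supported in $[0,r_0)$ with $\rho(0)=0$, let
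\begin{equation}\label{P}
P_\rho(x)=\int_{\bd}\frac{\rho(\abs{x-z})}{\abs{x-z}^{n-1}}\,\Psi(z,\xi)\,\xi\xi^T\,d\mu(z),\qquad \xi=\frac{x-z}{\abs{x-z}} .
\end{equation}
This field is smooth and positive semidefinite in $\Omega$. We extend it by zero outside $\Omega$. By Lemma~\ref{cones}(a) and polar coordinates centered at $z$,
\begin{equation}\label{polar}
\int_\Omega P_\rho:N\,dx=\int\!\!\int_0^{r_0}\rho(r)\,\xi^TN(z+r\xi)\,\xi\,dr\,d\pi
\end{equation}
for bounded Borel matrix fields $N$. In particular, $P_\rho$ is integrable. Taking $N=D^2\varphi$ with $\varphi\in C^\infty(\R^n)$ and integrating by parts twice in $r$, we find
\begin{equation}\label{parts}
\int_\Omega P_\rho:D^2\varphi\,dx=\rho'(0)\int\varphi\,d\mu+\int\!\!\int_0^{r_0}\rho''(r)\varphi(z+r\xi)\,dr\,d\pi .
\end{equation}

Fix a smooth $\chi\ge0$ supported in $[0,r_0)$ and equal to $1$ on $[0,r_0/2]$. Let $P=P_\rho$ for $\rho(r)=r\chi(r)$. Part (b) of the next lemma is the counterpart of the main estimate of \cite{KO}.

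\begin{lemma}\label{main}
The field $P$ has the following properties, with constants depending only on $\Omega$, $r_0$ and $\mathscr D_\mu$.
\begin{enumerate}[(a)]
\item $\dv^2P=\mu+\sigma$ in $\R^n$, where $\sigma\in C_c^\infty(\Omega)$. Both $P$ and $\sigma$ vanish where $d>r_0$.
\item If $d=d(x)\le d_0$ and $\alpha(x)=d^{2-n}\mu(B(x,3d/\kappa))$, then
\[
c\,\alpha(x)I\le P(x)\le C\alpha(x)I\quad\text{and}\quad \abs{\nabla P(x)}\le C\alpha(x)/d .
\]
\item For $z\in\bd$ and $r>0$,
\[
\int_{\{d<r\}}\tr P\le Cr^2\quad\text{and}\quad\int_{B(z,r)}\tr P\le Cr^2\mu(\Delta(z,Cr)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $\rho'(0)=1$, and $\rho''$ is supported in $[r_0/2,r_0)$. So the last term of \eqref{parts} is $\int\varphi\sigma$, where
\[
\sigma(x)=\int\rho''(\abs{x-z})\abs{x-z}^{1-n}\Psi(z,\xi)\,d\mu(z).
\]
This function is smooth and is supported in $\{x\in\Omega\colon \kappa r_0/2\le d(x)\le r_0\}$.

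(b) By Lemma~\ref{cones}(a), only points $z$ with $d\le\abs{x-z}\le d/\kappa$ contribute to \eqref{P}. For these the integrand is $O(d^{2-n})$ and its gradient in $x$ is $O(d^{1-n})$. This gives both upper bounds. For a unit vector $v$, we restrict the integral to the surface ball of Lemma~\ref{cones}(b) and get
\[
v^TP(x)v\ge c\,d^{2-n}\mu(\Delta_{x,v})\ge c\,\alpha(x).
\]
The last step uses the doubling property.

(c) If $\Psi(z',\xi)>0$, $0<s\le r_0$ and $d(z'+s\xi)<r$, then $s<r/\kappa$. If $z'+s\xi\in B(z,r)$, then also $\abs{z'-z}<r+r/\kappa$. Both estimates now follow from \eqref{polar}.
\end{proof}

We now pass from the adjoint equation to the elliptic measure.

\begin{lemma}\label{rep}
Let $A$ be a smooth positive definite matrix field in $\Omega$ with $\tr A=n$. Let $M=mA$ with $0\le m\in L^1(\Omega)$. Suppose that $M=P$ near $\bd$ and
\[
\dv^2M=\mu-\tau\quad\text{in }\R^n,
\]
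where $\tau$ is a finite signed measure with compact support in $\Omega$. Then $L=\sum a_{ij}\partial_i\partial_j$ belongs to $\LL$, and $\mu=\int\omega_L^x\,d\tau(x)$.
\end{lemma}

\begin{proof}
Near the boundary $A=nP/\tr P$. By Lemma~\ref{main}(b), $A$ is uniformly elliptic and $\abs{\nabla A}\le C/d$.

Fix $\varphi\in C^\infty(\R^n)$, let $u$ be the solution with boundary values $\varphi$, and put $w=u-\varphi$. Then $w$ is smooth in $\Omega$, tends to zero at $\bd$, and $Lw$ is bounded. The interior gradient estimate, rescaled to the ball $B=B(x,d(x)/2)$, gives
\[
d(x)\abs{\nabla w(x)}\le C\sup_B\abs{w}+Cd(x)^2\to0\qquad\text{as } d(x)\to0 .
\]
Choose $\zeta_\epsilon\in C_c^\infty(\Omega)$ equal to $0$ where $d\le\epsilon$ and to $1$ where $d\ge3\epsilon$, with $\abs{D^k\zeta_\epsilon}\le C\epsilon^{-k}$ for $k\le2$. For small $\epsilon$, the test function $\varphi+\zeta_\epsilon w$ equals $u$ on the support of $\tau$. Hence
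\[
\int\varphi\,d\mu-\int u\,d\tau=\int_\Omega M:D^2(\varphi+\zeta_\epsilon w).
\]
Since $M:D^2u=0$, the integrand on the right equals
\[
(1-\zeta_\epsilon)\,M:D^2\varphi+2\inn{M\nabla\zeta_\epsilon,\nabla w}+w\,M:D^2\zeta_\epsilon .
\]
This expression is supported in $\{d\le3\epsilon\}$, where it is bounded by $o(\epsilon^{-2})\tr P$. By Lemma~\ref{main}(c) its integral tends to zero. Thus $\int\varphi\,d\mu=\int u\,d\tau$, as claimed.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{Thm}]
Clearly (ii) implies (i).

\smallskip\noindent
(i)$\implies$(iii). The measure $\mu=\omega^p$ is doubling by Proposition~\ref{known}(c). Let $h$ be locally convex. Its boundary values are bounded below, so we may assume that they belong to $L^1(\omega^p)$. Let $u_h$ be the corresponding solution. Take $g\in C(\bd)$, and let $v(x)=\int\abs{h-g}\,d\omega^x$.

For $x$ near the boundary let $\Delta_x$ be one of the surface balls from Lemma~\ref{cones}(b). By \eqref{up},
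\[
h(x)\le g(z)+\abs{h(z)-g(z)}+Cd(x)\qquad\text{for all } z\in\Delta_x .
\]
Average over $\Delta_x$ with respect to $\omega^x$. Proposition~\ref{known}(b) yields
\[
h(x)\le\sup_{\Delta_x}g+C_1v(x)+Cd(x),
\]
where $C_1$ does not depend on $g$. Therefore the upper limit of $h-u_g-C_1v$ at $\bd$ is at most zero. By Lemma~\ref{max}, $h\le u_g+C_1v$ in $\Omega$.

Letting $g\to h$ in $L^1(\omega^p)$, we obtain $h\le u_h$ in $\Omega$. If equality holds at $p$, then $h$ is affine, again by Lemma~\ref{max}. This proves \eqref{jensen}.

\smallskip\noindent
(iii)$\implies$(ii). Applying \eqref{jensen} to $\pm x_i+\epsilon\abs{x}^2$ and letting $\epsilon\to0$, we see that $p$ is the barycenter of $\mu$. Choose $r_0<d(p)/2$, so that $P$ and $\sigma$ vanish near $p$. The set $U=\Omega\setminus\{p\}$ is connected.

We first solve the adjoint equation without regard to positivity. Let $\Gamma$ be the fundamental solution of the Laplacian with pole $p$, so that $\Delta\Gamma=-\delta_p$ and $\Gamma>0$ near $p$. Take $0\le\eta\in C_c^\infty(\Omega)$ equal to $1$ near $p$. Then $\Delta(\eta\Gamma)=-\delta_p+\sigma_1$ with $\sigma_1\in C_c^\infty(U)$, and
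\[
\dv^2(P+\eta\Gamma I)=\mu-\delta_p+\sigma+\sigma_1 .
\]
The left side annihilates affine functions, and so does $\mu-\delta_p$. By \eqref{solve} there is $Q\in C_c^\infty(U)$ with $\dv^2Q=-\sigma-\sigma_1$. The field
\[
M_0=P+\eta\Gamma I+Q
\]
satisfies $\dv^2M_0=\mu-\delta_p$. It equals $P$ near $\bd$ and $\Gamma I$ near $p$. In particular, it is positive definite outside a compact subset of $U$, and Lemma~\ref{alt} applies.

Suppose that case (a) of that lemma occurs, and let $M=M_0+T$. The field $A=nM/\tr M$ equals $I$ near $p$, so it is smooth and positive definite in $\Omega$. Lemma~\ref{rep} with $\tau=\delta_p$ gives $\mu=\omega_L^p$, which is (ii).

It remains to exclude case (b). Suppose $h$ is locally convex and nonaffine in $U$, with
\begin{equation}\label{neg}
\int_UM_0:D^2h\le0 .
\end{equation}
Let $B\Subset\Omega$ be a ball centered at $p$. On every chord of $B$ that misses $p$ the function $h$ is convex, so its slopes are bounded by its Lipschitz constant near $\partial B$. Such chords are dense. It follows that $h$ extends to a Lipschitz convex function on $B$. Thus $h$ is locally convex in $\Omega$. Since $\Delta h(B(p,r))\le Cr^{n-1}$, the measure $D^2h$ has no atom at $p$.

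We approximate $M_0$ from below by fields in $C_c^\infty(\Omega)$. For small $\epsilon$, let $b_\epsilon$ be a smooth probability density supported in $(\epsilon,2\epsilon)$, with mean $m_\epsilon$. Put
\[
\rho_\epsilon(r)=\chi(r)\int(r-s)_+\,b_\epsilon(s)\,ds .
\]
Then $0\le\rho_\epsilon\le r\chi$, the function $\rho_\epsilon$ vanishes near $0$, and
\[
\rho_\epsilon''=b_\epsilon+(r\chi)''-m_\epsilon\chi''.
\]
Let $\beta_\epsilon$ be a radial mollifier supported in $B(0,\epsilon)$. Then $\Gamma*\beta_\epsilon\le\Gamma$, with equality outside $B(p,\epsilon)$. Consequently
\[
M_\epsilon=P_{\rho_\epsilon}+\eta\,(\Gamma*\beta_\epsilon)I+Q
\]
belongs to $C_c^\infty(\Omega)$ and satisfies $M_\epsilon\le M_0$ in $U$.

We compute $\dv^2M_\epsilon$ with the help of \eqref{parts}. The terms $\sigma$ and $\sigma_1$ cancel against $\dv^2Q$. The term $m_\epsilon\chi''$ contributes $O(\epsilon)$ on a fixed compact subset of $\Omega$. By \eqref{neg},
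\[
\begin{split}
0&\ge\int_\Omega M_\epsilon:D^2h=\int_\Omega h\,\dv^2M_\epsilon\\
&=\int\!\!\int h(z+r\xi)\,b_\epsilon(r)\,dr\,d\pi-(h*\beta_\epsilon)(p)+O(\epsilon).
\end{split}
\]
As $\epsilon\to0$, the inner integral tends to $h(z)$, and it is bounded below by \eqref{up}. Fatou's lemma gives $\int h\,d\mu\le h(p)$, contrary to \eqref{jensen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Comp}]
We may assume that $\mu$ is a probability measure. Take $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ where $d\ge d_0$. Let
\[
M=P+\zeta I,\qquad m=\tfrac1n\tr M,\qquad A=M/m .
\]
Where $d\le d_0$, the ratio of the eigenvalues of $M$ is controlled by Lemma~\ref{main}(b). Elsewhere $I\le M\le CI$. This proves the assertion about the ellipticity constant.

We have $\dv^2M=\mu-\tau$ with $\tau=-\sigma-\Delta\zeta\in C_c^\infty(\Omega)$. Lemma~\ref{rep} and Proposition~\ref{known}(a) give
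\[
\mu=\int\omega^x\,\tau(x)\,dx\le C\omega^p .
\]

For the opposite inequality, exhaust $\Omega$ by smooth domains $\Omega_j\Subset\Omega$. Let $G_j$ and $\omega_j$ be the Green function and the elliptic measure of $L$ in $\Omega_j$ with pole $p$. Thus $G_j\ge0$, $G_j=0$ on $\partial\Omega_j$, and
\begin{equation}\label{green}
\int_{\Omega_j}G_j\,L\varphi=\int\varphi\,d\omega_j-\varphi(p),\qquad\varphi\in C^\infty(\R^n).
\end{equation}
Since the solutions $u_g$ are continuous on $\overline\Omega$, the measures $\omega_j$ converge weakly to $\omega^p$. The choice $\varphi=\abs{x}^2$ shows that $G_j$ is bounded in $L^1$. Away from $p$ we have $\dv^2(G_jA)=0$, an elliptic equation with smooth coefficients. So the functions $G_j$ are uniformly bounded on compact subsets of $\Omega\setminus\{p\}$ for large $j$.

Let $K\subset\Omega$ be a compact set whose interior contains $p$ and the support of $\tau$. In $\Omega_j\setminus K$ we have $\dv^2M=0$, so the quotient $q=G_j/m$ satisfies
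\[
0=\dv^2(qM)=M:D^2q+2\inn{\dv M,\nabla q}.
\]
By the maximum principle $G_j\le Cm$ in $\Omega_j\setminus K$, with $C$ independent of $j$.

Now let $z\in\bd$, and let $r$ be so small that $B(z,2r)$ misses $K$ and the support of $\zeta$. Apply \eqref{green} to a function $0\le\varphi\in C_c^\infty(B(z,2r))$ with $\varphi=1$ on $B(z,r)$ and $\abs{D^2\varphi}\le Cr^{-2}$. Letting $j\to\infty$, we obtain from Lemma~\ref{main}(c) and doubling that
\[
\omega^p(\Delta(z,r))\le Cr^{-2}\int_{B(z,2r)}\tr P\le C\mu(\Delta(z,r)).
\]
By differentiation of measures, $\omega^p\le C\mu$.
\end{proof}

\begin{proof}[Proof of the Main Result]
The second assertion is Theorem~\ref{Comp}. In the first, necessity follows from Proposition~\ref{known}(c) and the fact that affine functions are solutions.

Suppose $\Omega$ is convex and $\mu$ is doubling. Since $\mu$ has full support, its barycenter $p$ lies in $\Omega$. A locally convex $h$ is now convex. If $\ell$ is an affine function supporting $h$ at $p$, then $\int h\,d\mu\ge\ell(p)=h(p)$. In the case of equality, $h(z)=\ell(z)$ for a dense set of $z\in\bd$. Then $h=\ell$ on the corresponding segments $[p,z]$, and hence in $\Omega$. So \eqref{jensen} holds and Theorem~\ref{Thm} applies.
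\end{proof}

\begin{proof}[Proof of Proposition~\ref{par}]
We use the barycenter of a Gaussian weighting of $\mu$, familiar from Eldan's stochastic localization \cite{El}. Lift $\mu$ to a periodic doubling measure on $\R^n$. Let $\gamma_s$ be the Gaussian density with covariance $sI$, and define
\[
v(x,s)=\int\gamma_s(x-z)\,d\mu(z),\qquad T(x,s)=\frac1{v(x,s)}\int z\,\gamma_s(x-z)\,d\mu(z).
\]
Then $T=x+s\nabla\log v$. Its differential $DT$ in $x$ is the covariance matrix of $y=(z-x)/\sqrt s$ under the probability measure $v^{-1}\gamma_s(x-z)\,d\mu(z)$.

By \cite[Lemma 3.3]{KO}, for a doubling measure $\nu$ on $\R^n$ and $q\ge0$, the integral $\int\abs{y}^q\gamma_1\,d\nu$ is comparable to $\nu(B(0,1))$, with constants depending on $\mathscr D_\nu$, $q$ and $n$. Applied to rescalings of $\mu$, this gives $\abs{T-x}\le C\sqrt s$ and $DT\le CI$. For a unit vector $e$ and any $b\in\R$, we have $\abs{\inn{y,e}-b}\ge1/4$ on one of the balls $B(\pm e/2,1/4)$. So doubling also gives $DT\ge cI$.

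Thus $T(\cdot,s)$ is a diffeomorphism of $\R^n$. It commutes with integer translations and therefore descends to $\T^n$.

Both $v$ and $vT$ solve the equation $\partial_s=\frac12\Delta$, whence $v\,\partial_sT=\frac12v\Delta T+DT\,\nabla v$. For $\varphi\in C^\infty(\T^n)$, integration by parts yields
\[
\begin{split}
\frac d{ds}\int_{\T^n}\varphi(T)\,v
&=\frac12\int_{\T^n}v\,\big(\inn{\nabla\varphi(T),\Delta T}-\Delta(\varphi\circ T)\big)\\
&=-\frac12\int_{\T^n}v\,(DT)^2:D^2\varphi(T).
\end{split}
\]
Put $s=1-t$. Let $f_1(\cdot,t)$ be the density of the push-forward of $v\,dx$ under $T$, and let $A_1=\frac12(DT)^2\circ T^{-1}$. Then $f_1$ is smooth and positive for $t<1$, the field $A_1$ is bounded and uniformly elliptic, and $\partial_tf_1=\dv^2(f_1A_1)$. Moreover, $f_1\,dx\to\mu$ weakly as $t\to1$.

Let $f_0$ solve $\partial_tf_0=\Delta f_0$ on $\T^n$ with initial value $\delta_p$. Take a smooth $\lambda(t)\in[0,1]$ equal to $1$ for $t\le1/3$ and to $0$ for $t\ge2/3$. The function $\lambda'(f_0-f_1)$ has zero mean in $x$. Hence it equals $\Delta b$ for a smooth $b(x,t)$ that vanishes for $t\notin[1/3,2/3]$. Choose $\zeta\in C_c^\infty(0,1)$ with $\zeta(t)\ge\abs{b(x,t)}$, and define
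\[
f=\lambda f_0+(1-\lambda)f_1,\qquad fA=\lambda f_0I+(1-\lambda)f_1A_1+(b+\zeta)I .
\]
Then $\partial_tf=\dv^2(fA)$. The field $A$ is smooth, bounded and uniformly elliptic, and it equals $I$ for small $t$. By uniqueness for the forward equation, $f(\cdot,t)$ is the density of the diffusion at each time $t\in(0,1)$. Since $A$ is bounded, the diffusion converges as $t\to1$, and its limit has law $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{null}]
The first statement follows from Theorem~\ref{Comp} and Proposition~\ref{known}(c). Garnett, Killip and Schul \cite{GKS} constructed a doubling measure on $\R^{n-1}$, $n\ge3$, that charges a rectifiable curve. Restrict it to a closed ball containing the curve, transfer it to a hemisphere by a bi-Lipschitz map, and add its mirror image. The result is a doubling measure on $S^{n-1}$ that charges a rectifiable curve, and Theorem~\ref{Comp} applies.
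\end{proof}

\section{Concluding remarks}\label{remarks}

In probabilistic terms, $P$ is the occupation matrix of a mixture of Brownian motions, each confined to a line segment. Passing from this mixture to the single operator $L$ is analogous to the mimicking construction of Gy\"ongy \cite{Gy}. The doubling condition is what makes the resulting operator uniformly elliptic.

In a nonconvex domain, \eqref{jensen} says more than the barycenter condition. Consider a polygon shaped like the letter E, with its three prongs in $\{x_1>0\}$, and let $p$ lie in the middle prong. The function equal to $x_1$ on that prong and to zero elsewhere is locally convex. It violates \eqref{jensen} for any measure that gives sufficiently little mass to the middle prong, although such a measure can be doubling with barycenter $p$.

Beyond Lipschitz domains, locally convex functions can obstruct even Theorem~\ref{Comp}. Consider the spiral
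\[
\Omega=\{re^{i\theta}\colon 0<r<1,\ \abs{\theta-\log r}<\epsilon\}.
\]
It is the image of a sector under the bi-Lipschitz map $z\mapsto ze^{i\log\abs{z}}$. Its complement has positive density at every boundary point, so elliptic measures are still defined. Let $s=\theta-\log r$ and $h=r^{-1}(1+s-10s^2)$. In the polar frame the matrix $r^3D^2h$ depends only on $s$, and at $s=0$ it equals
\[
\begin{pmatrix}-15&18\\18&-22\end{pmatrix},
\]
which is negative definite. For small $\epsilon$ the function $h$ is therefore locally concave in $\Omega$ and comparable to $1/r$.

The maximum principle, applied to $\min(h,k)$ with $k\to\infty$, gives
\[
\int_{\bd}\abs{z}^{-1}\,d\omega_L^p(z)\le C\,h(p)\qquad\text{for every } L\in\LL .
\]
Arclength on $\bd$ is doubling, but $\abs{z}^{-1}$ is not integrable with respect to it. Hence no elliptic measure of this domain is comparable to arclength.

On the other hand, this domain is bi-Lipschitz equivalent to a disc, and pulling back the Laplacian gives a divergence form operator whose elliptic measure is comparable to arclength. Normalized to have mass one, this measure is doubling, so the two classes of operators behave differently here. To see that Theorem~\ref{Thm} fails as well, note that $-h$ has boundary value $-\infty$ at the origin. Thus Lemma~\ref{trace} is false in $\Omega$, and the integral in \eqref{jensen} need not be defined.

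\begin{question}
In a chord-arc domain, is there a scale-invariant form of \eqref{jensen} that, together with doubling, characterizes the elliptic measures of operators in $\LL$?
\end{question}

\bibliographystyle{amsplain}
\begin{thebibliography}{99}

\bibitem{Ba} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

\bibitem{CFK} L. Caffarelli, E. Fabes, and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. \textbf{30} (1981), 917--924.

\bibitem{DM} G. David and S. Mayboroda, \emph{Good elliptic operators on Cantor sets}, Adv. Math. \textbf{383} (2021), 107687.

\bibitem{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{FGMS} E. Fabes, N. Garofalo, S. Mar\'in-Malave, and S. Salsa, \emph{Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoamericana \textbf{4} (1988), 227--251.

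\bibitem{FK} E. Fabes and C. Kenig, \emph{Examples of singular parabolic measures and singular transition probability densities}, Duke Math. J. \textbf{48} (1981), 845--856.

\bibitem{FKP} R. Fefferman, C. Kenig, and J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. (2) \textbf{134} (1991), 65--124.

\bibitem{GKS} J. Garnett, R. Killip, and R. Schul, \emph{A doubling measure on $\R^d$ can charge a rectifiable curve}, Proc. Amer. Math. Soc. \textbf{138} (2010), 1673--1679.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{Gy} I. Gy\"ongy, \emph{Mimicking the one-dimensional marginal distributions of processes having an It\^o differential}, Probab. Theory Related Fields \textbf{71} (1986), 501--516.

\bibitem{KO} L. V. Kovalev and J. Onninen, \emph{An $N$-dimensional version of the Beurling--Ahlfors extension}, Ann. Acad. Sci. Fenn. Math. \textbf{36} (2011), 321--329.

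\bibitem{MMS} L. Modica, S. Mortola, and S. Salsa, \emph{A nonvariational second order elliptic operator with singular elliptic measure}, Proc. Amer. Math. Soc. \textbf{84} (1982), 225--230.

\bibitem{SY} M. V. Safonov and Y. Yuan, \emph{Doubling properties for second order parabolic equations}, Ann. of Math. (2) \textbf{150} (1999), 313--327.

\bibitem{St} V. Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

\bibitem{Wu} J.-M. Wu, \emph{Harmonic measures for elliptic operators of nondivergence form}, Potential Anal. \textbf{5} (1996), 45--59.

\end{thebibliography}

\end{document}
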